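\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\bd}{\mathbf d}
\newcommand{\bE}{\mathbf E}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}

\title[Failure of the h-principle for pinched distributions]{Failure of the existence h-principle for distributions with pinched generic Levi map}
\author{Claude}
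\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider distributions of rank $r$ and corank $k$ whose Levi map is, at every point and in a suitable frame, close to a fixed bracket $c$. This is an open $\mathrm{Diff}$-invariant relation of first order, and it has formal solutions on every parallelizable manifold of dimension $n=r+k$. We prove that, under two algebraic conditions on $c$, a closed manifold carrying a genuine solution is finitely covered by a nilmanifold or by $S^{n-1}\times S^1$. The conditions hold for generic $c$ when $r$ is large and $18\le k\le r^2/100$. Thus already the $0$-parametric $h$-principle fails: there is no genuine solution on the torus, nor on any closed simply connected manifold. This is in contrast with contact and Engel structures, with distributions of maximal growth and rank greater than two, and with generic brackets of corank two and odd rank. The proof deforms a Cartan connection adapted to the distribution by a parabolic flow which smooths it at larger and larger scales. The main estimate shows that the pinching survives an unbounded number of scales.
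\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be an $n$-dimensional manifold. A distribution of rank $r$ and corank $k=n-r$ on $M$ is a smooth section $D$ of the Grassmannian bundle $\mathrm{Gr}_r(TM)$. A basic global problem is to decide which manifolds carry a distribution satisfying a given differential relation $\mathcal R$, that is, a given subset of a jet bundle of $\mathrm{Gr}_r(TM)$. A section of the jet bundle with values in $\mathcal R$ is a \emph{formal solution}, and it is a \emph{genuine solution} if it is the jet of a distribution. The \emph{$0$-parametric}, or \emph{existence}, \emph{$h$-principle} asserts that every formal solution is homotopic to a genuine one. The \emph{multi-parametric $h$-principle} asserts the same for families, relative to the members which are already genuine \cite{Gromov86,EM}.

By a theorem of Gromov, both hold for open $\mathrm{Diff}$-invariant relations on open manifolds. On closed manifolds the principal known results are the following.
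\begin{enumerate}
\item The multi-parametric $h$-principle holds for even-contact distributions \cite{McDuff}, hyperbolic $(4,6)$-distributions \cite{MAdP}, and distributions of maximal growth and rank greater than two \cite{MA}. Jovanovic and Zelenko \cite{JZ} recently proved it for corank two distributions of odd rank with generic Levi map.
\item For contact structures it fails \cite{Bennequin}, but the existence $h$-principle holds in every dimension \cite{BEM}. The latter also holds for Engel structures \cite{CPPP}.
\end{enumerate}
Mart\'inez-Aguinaga and del Pino \cite[Section 1]{MAdP} ask which open conditions on the nilpotentisation of a distribution satisfy the $h$-principle, and where rigidity is to be found. As candidates in corank two they propose the elliptic, or fat, distributions. In all the cases listed above the only obstructions to existence are formal, and we know of no earlier open condition on the nilpotentisation for which another obstruction has been found.

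In the present paper we show that in higher corank such obstructions are the rule, and that they are very strong. Recall that the \emph{Levi map} of $D$ at $x$ is the map $\wedge^2D(x)\to T_xM/D(x)$ induced by the Lie bracket. Put $V=\R^r$ and $W=\R^k$. A \emph{graded frame} at $x$ is a pair of isomorphisms $D(x)\cong V$ and $T_xM/D(x)\cong W$. It turns the Levi map into an element of $\wedge^2V^*\otimes W$.

An element $c\in\wedge^2V^*\otimes W$ is the bracket of a nilpotent Lie algebra $\n=V\oplus W$. Let $\s=\n\oplus\R E$, where $\ad E$ equals $-1$ on $V$ and $-2$ on $W$. Give $W$, $V$, $E$ the degrees $-2$, $-1$, $0$. Then the cohomology $H^2(\n,\s)$ is graded.

\begin{definition}\label{stiff}
The bracket $c$ is called \emph{stiff} if
\begin{enumerate}
\item $c$ is stable for $\mathrm{SL}(V^{\mathbb C})\times\mathrm{SL}(W^{\mathbb C})$, i.e.\ its orbit is closed and its stabilizer is finite;
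\item $H^2(\n,\s)$ vanishes in all positive degrees.
\end{enumerate}
\end{definition}

For $\varepsilon>0$ we consider the following open $\mathrm{Diff}$-invariant relation.
\medskip

\textbf{Relation $\mathfrak R(c,\varepsilon)$:} \emph{A $1$-jet of a distribution belongs to $\mathfrak R(c,\varepsilon)$ if, in some graded frame, its Levi map is at distance less than $\varepsilon$ from $c$.}
\medskip

For $k=2$, odd $r$, generic $c$ and small $\varepsilon$, this is exactly the relation treated in \cite{JZ}. For stiff brackets we prove the following.

\begin{theorem}\label{main}
For every stiff $c$ there is $\varepsilon>0$ such that any closed connected manifold carrying a distribution which satisfies $\mathfrak R(c,\varepsilon)$ has a finite cover diffeomorphic to
\begin{enumerate}
\item a nilmanifold with first Betti number at most $r$, or
\item $S^{n-1}\times S^1$.
\end{enumerate}
\end{theorem}

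Both cases occur for every $\varepsilon$. A rational bracket close to $c$ defines a nilpotent group with a lattice, and the left-invariant distribution descends to the quotient. If $N$ is the simply connected group of $\n$, then the quotient of $N\setminus\{0\}$ by a dilation is $S^{n-1}\times S^1$.

The next proposition shows that stiffness is typical.

\begin{proposition}\label{generic}
The stiff brackets contain a nonempty Zariski open subset of $\wedge^2V^*\otimes W$ in each of the following cases: $(r,k)=(20,9)$; $r\ge41$ and $18\le k\le 3r-74$; $r$ is sufficiently large and $18\le k\le r^2/100$.
\end{proposition}

The map sending a $1$-jet to its Levi map is a fibration with affine fibers. Hence $\mathfrak R(c,\varepsilon)$ has formal solutions on every parallelizable $n$-manifold, such as $T^n$ or $S^3\times S^{n-3}$, and we obtain the following.

\begin{corollary}
Let $(r,k)$ be as in Proposition \ref{generic}, let $c$ be generic and let $\varepsilon$ be small. Then $\mathfrak R(c,\varepsilon)$ does not satisfy the $0$-parametric $h$-principle. It has formal solutions, but no genuine ones, on the torus $T^n$ and on every closed parallelizable $n$-manifold whose fundamental group is finite or is not virtually nilpotent.
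\end{corollary}

The rank may be odd here. Then every $2$-form on $D$ is degenerate, so this rigidity is unrelated to fatness.

The closest earlier results concern the case when the Levi map is everywhere isomorphic to $c$, which is not an open condition. Condition (2) of Definition \ref{stiff} then makes $D$ locally flat, so that $M$ is a similarity manifold modelled on $N$. Closed similarity manifolds were classified by Fried \cite{Fried} for $\R^n$, by Miner \cite{Miner} for Heisenberg groups, and by Alexandre \cite{Alexandre} for Carnot groups. Theorem \ref{main} is not a perturbation of these results. The number $\varepsilon$ does not depend on $M$, and the relation bounds no derivative of the Levi map. So the torsion and the curvature of $D$ may be arbitrarily large.

The proof uses that a smooth distribution is almost flat at a sufficiently small scale. We attach to $D$ a Cartan connection and evolve it by a Yang--Mills type flow, an idea due to Min-Oo and Ruh \cite{MR}, while continuously enlarging the scale. There are two difficulties. First, the deviation of the Levi map from $c$ is scale invariant, so errors might accumulate over the unbounded number of scales. We exclude this by a weighted energy estimate, which rests on the hypoellipticity of complexes of Rumin type \cite{Rumin,DH}. Second, a distribution does not determine a unit of length, so the scale must grow at different speeds at different points. We let a fast diffusion equation choose the speed. In the end, either $M$ becomes almost flat in the sense of Gromov \cite{Gromov78}, or the flow slows down everywhere and we prove a stable version of Fried's theorem.

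In Section \ref{cartan} we collect what is needed about Cartan connections. Theorem \ref{main} is proved in Section \ref{proof}. The flow is introduced in Subsection \ref{prelim} and estimated in Subsections \ref{speed}--\ref{energy}, and its two outcomes are treated in Subsections \ref{nil} and \ref{hopf}. Proposition \ref{generic} is proved in Appendix \ref{app}.

\section{Cartan forms and their curvature}\label{cartan}

Fix a stiff $c$ and put $Q=r+2k$. Stability implies that $c$ is onto and that every grading-preserving derivation of $\n$ is a multiple of $\ad E$. The letter $C$ denotes constants which, unless stated otherwise, depend only on $c$.

Let $e_A$ be the standard basis of $V\oplus W$ and $\xi^A$ the dual basis. Put $|A|=1$ if $e_A\in V$ and $|A|=2$ if $e_A\in W$. Repeated indices which are not free are summed. The cochains $\cC^i=\wedge^i\n^*\otimes\s$ carry the standard inner product, the differential $\partial$, and the operator $\bE$ which multiplies the part $\cC^i_j$ of degree $j$ by $j$. The degrees in $\cC^2$ are $0,\dots,4$, and those in $\cC^3$ are $1,\dots,6$. For $K\in\cC^2$ we write $K=K_0+K_+$, where $K_0\in\cC^2_0=\wedge^2V^*\otimes W$.

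A \emph{Cartan form} on $M$ is an $\s$-valued $1$-form $\omega=\theta+\vartheta E$ whose $\n$-part $\theta$ is a coframe. It defines the dual frame $X_A$, the metric $g$ in which this frame is orthonormal, and the volume form $\mu$. Using $\theta$, we identify $\s$-valued forms with $\cC^\bullet$-valued functions. The \emph{curvature} is $K=d\omega+\frac12[\omega,\omega]$. The structure functions of the frame equal the structure constants $c_{AB}^C$ of $\n$ plus a linear function of $(K,\vartheta)$. For a function $h$, the \emph{rescaled form}
\[
\omega^h=e^{h\ad E}\theta+(\vartheta-dh)E
\]
has frame $e^{|A|h}X_A$ and curvature $e^{h\bE}K$.

Put
\[
\nabla_A=X_A+\vartheta_A\bE,\qquad \bd=\xi^A\wedge\nabla_A+\partial,\qquad \bd^*=-\iota_A\nabla_A+\partial^* .
\]
For an $\s$-valued form $a$, the covariant derivative $da+[\omega,a]$ equals $\bd a$ plus a bilinear function of $(K,a)$ which adds degrees. Since $\cC^3_0=0$, the Bianchi identity says that
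\begin{equation}\label{bianchi}
\bd K\ \text{ is a quadratic polynomial in $K$, each term of which has a factor from } K_+ .
\end{equation}
Likewise, a variation $\dot\omega=a$ gives $\dot K=\bd a+K\star a$, where $\star$ is a fixed bilinear map which adds degrees. Define $\cB(K)\in\cC^1$ by $\langle\cB(K),a\rangle=\langle K,K\star a\rangle$, and set
\[
\cA=\bd^*K+\cB(K).
\]
Since $\xi^A\wedge\bE a=(\bE-|A|)(\xi^A\wedge a)$, we have
\begin{equation}\label{parts}
\langle K,\bd a+K\star a\rangle=\langle\cA,a\rangle+\sum_A(X_A-|A|\vartheta_A)\langle K,\xi^A\wedge a\rangle+2\langle\bE K,\vartheta\wedge a\rangle .
\end{equation}
A constant rescaling shows that $K\star\ad E=\bE K$. So for $K\in\cC^2_0$ the element $\cB(K)\in\cC^1_0$ is orthogonal to $\ad E$, which spans $\ker\partial\cap\cC^1_0$. Therefore
\begin{equation}\label{Bimage}
\cB(\cC^2_0)\subset\partial^*\cC^2_0 .
\end{equation}

We write $XF$ for the tuple $(X_AF)$, and $\|F\|_i$ for the $C^{i,1/2}$ norm defined by the frame and by $g$. Throughout, $s$ is a large integer, fixed in Step 3 of Subsection \ref{hopf}. For $y\in\n$ let $\exp_x(y)$ be the image of $x$ under the time-one flow of $y^AX_A$. Along rays, $\exp_x^*\theta$ solves a linear ODE whose coefficients are the structure functions. This has two consequences. First, a bound on $\|K\|_s+\|\vartheta\|_s$ makes $\exp_x^*\theta$ a $C^s$-bounded coframe on a ball of definite size. Second, on each bounded subset of $\n=N$ the form $\exp_x^*\theta$ tends to the Maurer--Cartan form $\omega_0$ as $\sup(|K|+|\vartheta|)\to0$. We never need $\exp_x$ to be injective.

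We shall use Schauder estimates in the following form.

\begin{lemma}\label{schauder}
Let $\omega(t)$, $0\le t\le T$, be Cartan forms on a closed manifold, let $\alpha>0$ be a function, and let $2\le i\le s$. Assume bounds on $\|K\|_s+\|\vartheta\|_s$, on the $\|\cdot\|_{i-1}$ norm of the coefficients of $\alpha^{-1}\dot X_A$, and on the $C^{i-2}$ norm of $X\log\alpha$. If $\dot F=\alpha(X_AX_AF+f)$, then
\[
\sup_t\|XF\|_{i-1}\le C\Bigl(\|XF(0)\|_{i-1}+\sup|XF|+\sup_t\|f\|_{i-2}\Bigr),
\]
where $C$ depends on these bounds, but not on $T$ or on the size of $\alpha$.
\end{lemma}

\begin{proof}
Given $(x_0,t_0)$, pull back by the map $\exp_{x_0}$ of time $t_0$, and use $\int\alpha(x_0,t)\,dt$ as the new time. On a backward cylinder of definite size, truncated at $t=0$, the equation is uniformly parabolic and its coefficients are bounded in $C^{i-2,1/2}$ in space. Testing against a bump function bounds the oscillation of $F$ there by $C(\sup|XF|+\sup|f|)$. Now apply the interior Schauder estimates in the space variables, which require no regularity of the coefficients in time \cite{Brandt,Knerr}.
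\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Preliminaries}\label{preliminaries}\label{prelim}

The quotient of $\mathrm{GL}(V)\times\mathrm{GL}(W)$ by the dilations $e^{t\ad E}$ acts properly, with finite stabilizers, on the set of stable brackets \cite{MFK}. Choose a slice through $c$. Let $D$ satisfy $\mathfrak R(c,\varepsilon)$ with $\varepsilon$ small. The graded frames in which the Levi map lies in the slice form, modulo dilations, a finite cover of $M$. Replace $M$ by a component of this cover, and choose a global field of such frames and a complement to $D$.

We get a Cartan form with $\vartheta=0$ for which $K_0$ is the difference between $c$ and the Levi map. So $\sup|K_0|$ tends to zero with $\varepsilon$. Rescaling by a constant $h\to-\infty$ does not change $K_0$, and it makes $K_+$ and all derivatives of $K$ tend to zero. Thus, after renaming $\varepsilon$, we may assume that $M$ carries a Cartan form with
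\begin{equation}\label{initial}
\vartheta=0,\qquad\|K\|_s\le\varepsilon .
\end{equation}

The flow depends on two large constants $\Lambda,\ell$ and a small constant $\gamma$. Let $Y_A=\ell^{|A|}X_A$ be the frame of $\hat\omega=\omega^{\log\ell}$. We denote its metric by $\hat g$ and its norms by $\|\cdot\|^\wedge_i$. Put $\sigma=\frac1{2n}$, $p=\frac1{1+\sigma}$, and
\[
\tau_A=\Lambda\vartheta(Y_A),\qquad m=1-Y_A\tau_A-|\tau|^2,\qquad u=m^p,\qquad\psi=\log u,\qquad\alpha=\frac{pu}m,\qquad v=\frac u{\Lambda\gamma}.
\]
On Cartan forms with $m>0$ we consider the equation
\begin{equation}\label{flow}
\dot\omega=-v\cA+\gamma\bigl(v[E,\theta]-dv\,E\bigr).
\end{equation}
The first term smooths the curvature. The second is a rescaling with speed $\dot h=\gamma v$. With $a=-v\cA$ we have
\begin{equation}\label{evol}
\dot X_A=v\bigl(\gamma|A|X_A+\cA_A^BX_B\bigr),\qquad \dot K=\bd a+K\star a+\gamma v\bE K .
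\end{equation}
Differentiating \eqref{bianchi} once and using $\xi^A\iota_B+\iota_B\xi^A=\delta^A_B$, we get
\begin{equation}\label{heat}
v^{-1}\dot K=X_AX_AK+O\bigl(|XK|+|K_+|+|\cA|\bigr).
\end{equation}
Here the remainder is a linear combination of the components of $XK$, $K_+$ and $\cA$, with coefficients polynomial in $K,\vartheta,X\vartheta,X\psi$.

Short-time existence follows from DeTurck's trick \cite{DeTurck}. Equation \eqref{flow} is $\mathrm{Diff}$-invariant, and the principal part of $\cA$ is $d^*d\omega$. Add to the right-hand side the Lie derivative of $\omega$ along $(\dv\theta^A)X_A$, where $\dv$ is the $g$-trace of the derivative with respect to a fixed connection. The resulting system is quasilinear, and its symbol at a covector $\xi$ is block triangular. The eigenvalues are $-v|\xi|_g^2$ and $-|\xi|^2_g$ on $\theta$, and $-v|\xi|^2_g$ and $-\alpha|\xi|^2_{\hat g}$ on $\vartheta$. So the system is parabolic. It has a smooth solution for a time controlled by a $C^3$ bound on $\omega$ in fixed coordinates and by lower bounds on $m$ and $|\det\theta|$.

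\begin{proposition}\label{apriori}
There are constants $N_0,\Lambda,\gamma$ with the following property. If $\ell$ is large, $\delta>0$ is small in terms of $\ell$, and $\varepsilon$ is small in terms of $\delta$, then every solution of \eqref{flow}, \eqref{initial} on a closed connected manifold satisfies, at all times,
\begin{equation}\label{boot}
\|\tau\|_s^\wedge+\|Y\psi\|^\wedge_{s-1}\le N_0,\qquad\|K\|_s\le\delta .
\end{equation}
\end{proposition}

At $t=0$ we have $\tau=0$ and $\psi=0$. By continuity it suffices to assume \eqref{boot} on $[0,T]$ and to deduce it with $N_0/2$ and $\delta/2$. This is done in the next three subsections.

\subsection{Estimates for the speed}\label{speed}

In this subsection the constants $C$ do not depend on $N_0$. Denote by $\cE$ any polynomial in $\tau,Y\tau,Y\psi,K,XK,XXK$ each term of which either contains $K$ or one of its derivatives, or has a coefficient of size $O(1/\Lambda)$. Under \eqref{boot}, $\|\cE\|^\wedge_{s-2}$ is as small as we wish, provided that $\Lambda$ is large in terms of $N_0$ and that $\delta$ is small in terms of all the other constants. We have
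\[
[Y_A,Y_B]=(c_{AB}^C+\cE)Y_C,\qquad Y_A\tau_B-Y_B\tau_A=c_{AB}^C\tau_C+\cE,
\]
where the two terms $\cE$ involve only $\tau$ and $K$. By \eqref{flow}, $\dot Y_A=\alpha\,\cE Y$ and $\dot\tau_A=-Y_Au+u\cE$. Hence $\dot m=Y_AY_Au+2\tau_AY_Au+u\cE$. Note that $du=\alpha\,dm$. In terms of the operator $\square=\alpha^{-1}\partial_t-Y_AY_A-2\tau_AY_A$ we obtain
\begin{equation}\label{gauge}
\square\tau_A=c_{AB}^C(Y_B\tau_C+Y_C\tau_B+2\tau_B\tau_C)+\cE,\qquad\square u=u\cE,\qquad\square\psi=|Y\psi|^2+\cE .
\end{equation}

We now argue as in the Li--Yau gradient estimate. Since
\[
n|Y\tau|^2\ge(m+|\tau|^2-1)^2\ge\tfrac12(m^2+|\tau|^4)-1,
\]
the first equation gives
\begin{equation}\label{tau}
\square|\tau|^2\le-2|Y\tau|^2+C|\tau||Y\tau|+C|\tau|^3+1\le-|Y\tau|^2-\frac{m^2+|\tau|^4}{8n}+C .
\end{equation}
The maximum principle for $|\tau|^2+u$ yields $|\tau|+m\le C$.

Next differentiate the equation for $\psi$, using $\alpha=pe^{-\sigma\psi}$:
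\begin{align*}
\tfrac12\square|Y\psi|^2\le{}&-|YY\psi|^2+\langle Y\psi,Y|Y\psi|^2\rangle-\sigma|Y\psi|^2\bigl(Y_AY_A\psi+|Y\psi|^2\bigr)\\
&+C|Y\psi||YY\psi|+C(1+|Y\tau|)|Y\psi|^2+1 .
\end{align*}
By the choice of $\sigma$, we have $\sigma|Y\psi|^2|Y_AY_A\psi|\le\frac12|YY\psi|^2+\frac\sigma4|Y\psi|^4$. So, for some constant $C_1$,
\[
\tfrac12\square|Y\psi|^2\le\langle Y\psi,Y|Y\psi|^2\rangle-\tfrac\sigma2|Y\psi|^4+C_1(|Y\tau|^2+1).
\]
Consider a maximum of $\frac12|Y\psi|^2+(C_1+1)|\tau|^2$ with $t>0$. There $Y|Y\psi|^2=O(|Y\tau|)$, so by \eqref{tau}
\[
0\le C|Y\psi||Y\tau|-\tfrac\sigma2|Y\psi|^4-|Y\tau|^2+C .
\]
It follows that $|Y\psi|\le C$ everywhere.

Finally apply Lemma \ref{schauder} to \eqref{gauge}, in the frame $Y$. For $i=2$ the inhomogeneous terms satisfy $\|f\|_0^\wedge\le C(1+\|\tau\|_1^\wedge+\|Y\psi\|_0^\wedge)$, because $\tau$ and $Y\psi$ are bounded. They are absorbed by interpolation, and so is $\sup|Y\tau|$. For $i=3,\dots,s$ the inhomogeneous terms and $Y\log\alpha$ are bounded by the previous step. Thus $\|\tau\|^\wedge_s+\|Y\psi\|^\wedge_{s-1}\le C$. We take $N_0=2C$ and then fix $\Lambda$.

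\subsection{A coercive estimate}\label{coercive}

We first work on $N$ with its Maurer--Cartan form. Then the $X_A$ are left-invariant, and $\bd$ is the differential of a flat bundle. Write $\bd=\partial+d_1+d_2$, where $d_1$ and $d_2$ involve the derivatives along $V$ and along $W$. These operators make sense with coefficients in any $\n$-module. Cartan's formula reads
\begin{equation}\label{homotopy}
\bd\iota_y+\iota_y\bd=X_y+\ad_y,\qquad y\in\n,
\end{equation}
where $\ad_y$ is the natural, nilpotent, action on cochains. In a nontrivial irreducible unitary representation of $N$ some $X_y$ acts by a nonzero scalar. Hence \emph{the complex with coefficients in the smooth vectors of such a representation is exact.}

Choose a subadditive homogeneous norm $|y|$ on $N$ whose balls $B_R$ are convex \cite{HS}, and write $\|\cdot\|_{B_R}$ for $L^2$ norms. For $K\colon N\to\cC^2$ let $\phi$ be the orthogonal projection of $K_0$ to $\ker\partial^*$. Let $X_V\phi$ be the tuple of its derivatives along $V$, and put
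\[
\cD^*\phi=-\sum_{|A|=1}\iota_AX_A\phi,\qquad JK=(XK,\,K_+,\,\partial^*K_0).
\]
The point of the next lemma is that $C_\kappa$ does not depend on $R$.

\begin{lemma}\label{model}
For every $\kappa>0$, all large $R$, every smooth $K$ and every constant $K^c\in\cC^2_0$,
\[
\|JK\|_{B_R}\le\kappa\|JK\|_{B_{8R}}+C_\kappa\bigl(\|\bd^*K\|_{B_{8R}}+R^{-1}\|K-K^c\|_{B_{8R}}\bigr)+C_{\kappa,R}\|\bd K\|_{B_{8R}} .
\]
\end{lemma}

\begin{proof}
On a convex domain the equation $\bd K'=\bd K$ has a smooth solution whose $H^1$ norm is bounded by the $L^2$ norm of $\bd K$ \cite{IL}. So we may assume that $\bd K=0$.

\smallskip
\emph{Step 1. We claim that}
\begin{equation}\label{rockland}
\|X_V\phi\|_{B_R}\le C\bigl(\|\cD^*\phi\|_{B_{2R}}+R^{-1}\|K-K^c\|_{B_{2R}}\bigr).
\end{equation}
Let $\partial^{-1}$ be the pseudo-inverse of $\partial$. Following Rumin \cite{Rumin}, define $S=\sum_{j\ge0}S_j$ by
\[
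S_{-1}=0,\qquad S_0\phi=\phi,\qquad S_j=-\partial^{-1}(d_1S_{j-1}+d_2S_{j-2}).
\]
By subtracting from $K$ suitable terms $\bd a_0,\bd a_1,\dots$, where $a_j$ has values in $\cC^1_j$, we obtain a closed form which is orthogonal to $\operatorname{im}\partial$ and has degree zero part $\phi$. By stiffness its other components are orthogonal to $\ker\partial$, so it equals $S\phi$. Thus $P_j\phi=0$ for $1\le j\le6$, where $P_j$ is the degree $j$ component of $\bd S$. The operator $P_j$ is left-invariant and homogeneous of order $j$.

Let $\cD$ be the formal adjoint of $\cD^*$, and consider the homogeneous operator
\[
L=(\cD\cD^*)^{60}+\sum_{j=1}^6(P_j^*P_j)^{60/j}
\]
of order $120$. It satisfies the Rockland condition, i.e.\ it is injective on the smooth vectors of every nontrivial irreducible unitary representation. Indeed, there $L\phi=0$ gives $\cD^*\phi=0$ and $\bd S\phi=0$. By exactness $S\phi=\bd a$, and then $\|\phi\|^2=\langle\phi,d_1a_{-1}+\partial a_0\rangle=0$.

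A matrix Rockland operator gains its full order in the local Heisenberg Sobolev scale \cite[Theorem A and Corollary 3.24]{DH}. If $P_j\phi=0$ for all $j$ and $\cD^*\phi\in L^2$, then $L\phi$ lies in the local space of order $-119$, and therefore $X_V\phi\in L^2_{\rm loc}$. For such $\phi$ the closed graph theorem gives $\|X_V\phi\|_{B_1}\le C(\|\cD^*\phi\|_{B_2}+\|\phi\|_{B_2})$. Subtracting a constant and dilating, we get \eqref{rockland}.

\smallskip
\emph{Step 2. Every solution of $\bd K=\bd^*K=0$ on $N$ for which $\|K\|_{B_R}$ grows polynomially is a polynomial.}
Let $y\in W$ and $Z=X_y$. Then $Z$ commutes with $\bd$ and $\bd^*$, and $\ad_y^2=0$. By \eqref{homotopy}, $Z^2K=\bd a$ with $a=\iota_y(Z-\ad_y)K$. Since $\bd^*Z^2K=0$, integration by parts against the square of a cutoff function gives
\[
\|Z^2K\|_{B_R}\le CR^{-1}\|a\|_{B_{2R}}\le CR^{-1}\|K\|_{B_{4R}},\qquad R\ge1 .
\]
The second inequality is the interior estimate for the elliptic system $(\bd,\bd^*)$. Iterating, we see that a high power of $Z$ kills $K$. So $K$ is polynomial in the central coordinates. Its coefficients are tempered functions on $V$. By descending induction on the degree, each of them solves a constant coefficient system with polynomial right-hand side. The symbol of this system is injective at nonzero frequencies, by the exactness for characters. Hence the Fourier transform of each coefficient is supported at the origin.

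\smallskip
\emph{Step 3.} Consider the solutions of $\bd K=\bd^*K=0$ with constant $JK$. For them $K-\phi$ is constant, so $\cD^*\phi=(\bd^*K)_{-1}=0$. If in addition $X_V\phi=0$, then $K$ is a constant with $\partial K=\partial^*K=0$, and $JK=0$ by stiffness. Hence $|JK|\le C_2|X_V\phi|$ for all these solutions, with some constant $C_2$.

We claim that for every $\kappa>0$ there is $R_1$ such that all closed $K$ on $B_{R_1}$ satisfy
\begin{equation}\label{soft}
\|\cD^*\phi\|_{B_1}+\bigl(\|JK\|_{B_1}-C_2\|X_V\phi\|_{B_1}\bigr)_+\le\kappa\Bigl(\int_{B_{R_1}}\frac{|JK|^2\,dy}{(1+|y|)^{Q+1}}\Bigr)^{1/2}+R_1\|\bd^*K\|_{B_{R_1}} .
\end{equation}
Otherwise take counterexamples with $R_1\to\infty$. Normalize them so that the integral equals $1$ and $\phi$ has mean zero on $B_1$. They are bounded in $H^1_{\rm loc}$, and $\bd^*K\to0$ in $L^2$. By ellipticity a subsequence converges strongly in $H^1_{\rm loc}$. By the Poincar\'e inequality and Step 2 the limit is a polynomial solution. Its weighted integral over $N$ is finite, so $JK$ is constant. Thus the left-hand side of \eqref{soft} vanishes in the limit, although it is at least $\kappa$. This proves \eqref{soft}.

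Let $R\ge R_1$. Apply \eqref{soft} to left translates of $K$, square, and integrate over the centers. As the weight is integrable, we get
\begin{align*}
\|JK\|_{B_R}&\le C\|X_V\phi\|_{B_{3R}}+C\kappa\|JK\|_{B_{3R}}+C_\kappa\|\bd^*K\|_{B_{3R}},\\
\|\cD^*\phi\|_{B_{6R}}&\le C\kappa\|JK\|_{B_{8R}}+C_\kappa\|\bd^*K\|_{B_{8R}} .
\end{align*}
Together with \eqref{rockland} for the radius $3R$, this proves the lemma.
\end{proof}

\begin{lemma}\label{garding}
There is a constant $C$ such that for every large $R$ there is $\eta_R>0$ with the following property. Let $\omega$ be a Cartan form on a closed manifold $M$, let $w>0$ be Lipschitz, and let $\bar K\colon M\to\cC^2_0$ be smooth. If $|K|$, $|\vartheta|$, $|\bar K|$ and $|X\log w|$ are at most $\eta_R$, then
\[
\int w\bigl(|XK|+|K_+|\bigr)^2d\mu\le C\int w\bigl(|\cA|^2+|X\bar K|^2+R^{-2}|K-\bar K|^2\bigr)d\mu .
\]
\end{lemma}

\begin{proof}
Put $q_0=|XK|+|K_+|$, and let $o(1)$ refer to $\eta_R\to0$ with $R$ fixed. Pull all functions back by $\exp_x$. Let $K^c$ be the mean of $\bar K$ over $B_{8R}$. By \eqref{Bimage} there is a constant $K'\in\cC^2_0$ with $\partial^*K'=\cB(K^c)$. By \eqref{bianchi} and the definition of $\cA$, the \emph{flat} operators satisfy
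\[
|\bd(K+K')|\le o(1)q_0,\qquad|\bd^*(K+K')|\le|\cA|+o(1)\bigl(q_0+|K-K^c|\bigr),
\]
and $q_0/2\le|J(K+K')|\le C(q_0+|\bd^*(K+K')|)$. The Poincar\'e inequality on $N$ gives
\[
\|K-K^c\|_{B_{8R}}\le\|K-\bar K\|_{B_{8R}}+CR\|X\bar K\|_{B_{CR}} .
\]
Apply Lemma \ref{model} to $K+K'$ and the constant $K^c+K'$. For small $\eta_R$ we get
\[
\|q_0\|^2_{B_R}\le C\kappa^2\|q_0\|_{B_{8R}}^2+C_\kappa\bigl(\|\cA\|^2_{B_{CR}}+\|X\bar K\|^2_{B_{CR}}+R^{-2}\|K-\bar K\|^2_{B_{CR}}\bigr).
\]
Multiply by $w(x)$ and integrate over $x\in M$. For fixed $y\in B_{CR}$ the map $x\mapsto\exp_x(y)$ is a diffeomorphism of $M$. It preserves $w\mu$ up to a factor $1+o(1)$, because $\dv_\mu X_A=O(|K|+|\vartheta|)$. So each term becomes the corresponding integral over $M$ times the volume of a ball, up to such a factor. Choosing $\kappa$ small, independently of $R$, we absorb the first term on the right.
\end{proof}

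\subsection{Preservation of the pinching}\label{energy}

We now complete the proof of Proposition \ref{apriori}. Fix $x_0\in M$. By \eqref{boot} the curvature of $\hat g$ is bounded. Let $C_3$ exceed the resulting bound on the exponential growth rate of volumes. Define a measure, \emph{independent of time}, by
\[
\nu=e^{-C_3\operatorname{dist}_{\hat g(T)}(x_0,\cdot)}\mu(T).
\]
There is $\eta=C/\ell$ which bounds $|\vartheta|$, $|X\vartheta|$ and $|X\log v|$ on $[0,T]$, and $|X\log(\nu/\mu)|$ at time $T$. We take $\eta\ll\gamma$ and $\delta\ll\eta\gamma^2\ell^{-2}$. The constants $C$ below do not depend on $\gamma,\ell,\delta,T$. Put
\[
q=|K_+|+|XK|+|XXK|+|\cA|,\qquad[f]=\int_0^T\!\!\int_Mv|f|^2\,d\nu\,dt,\qquad I=\int_M|K(T)|^2d\nu .
\]
Our aim is to prove that $I\le C\varepsilon^2\nu(M)$. We repeatedly use the following inequality of Hardy type, obtained by integrating $\partial_t|F|^2\ge\lambda v|F|^2-\lambda^{-1}vf^2$:
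\begin{equation}\label{hardy}
\langle\dot F,F\rangle\ge\lambda v|F|^2-vf|F|\quad\Longrightarrow\quad[F]\le\lambda^{-1}\int|F(T)|^2d\nu+\lambda^{-2}[f].
\end{equation}

\smallskip
\emph{Step 1: the measure $\nu$ at earlier times.}
Put $\zeta_A=\dv_\nu X_A+|A|\vartheta_A$. A rescaling by any function $h$ multiplies $\zeta_A$ by $e^{|A|h}$, since the derivatives of $h$ cancel. Hence \eqref{flow} gives
\[
\bigl|\dot\zeta_A-\gamma v|A|\zeta_A\bigr|\le C\delta v|\zeta|+Cvq .
\]
Also $|\zeta(T)|\le C\eta$. Let $z(t)=\exp\bigl(-\frac\gamma2\int_t^Tv\bigr)$, and let $\bar z$ solve $\dot{\bar z}=\frac\gamma2v\bar z-Cvq$ with $\bar z(T)=0$. By comparison and \eqref{hardy},
\begin{equation}\label{zeta}
|\zeta|\le C\eta z+\bar z,\qquad0\le\bar z\le C\delta/\gamma,\qquad[\bar z]\le C\gamma^{-2}[q].
\end{equation}
In particular $|X\log(\nu/\mu)|\le C\eta$ at all times.

By \eqref{evol}, a function $f$ on $M$ satisfies $|X(t)f|\le\frac{z(t)}{z(t')}|X(t')f|$ for $t\le t'$. Applying this to $f=v(t')$ and integrating over $t'$, we obtain $|Xz|\le\eta z$.

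\smallskip
\emph{Step 2: the energy inequality.}
Differentiate $\frac12\int(2-z)|K|^2d\nu$ using \eqref{evol} and \eqref{parts}, and integrate by parts. The result is at most
\[
\int v\Bigl(-|\cA|^2+C|\cA||K|\bigl(|\zeta|+|Xz|\bigr)+C\eta|\cA||K_+|+C\gamma|K_+|^2-\frac\gamma4z|K|^2\Bigr)d\nu .
\]
The second term is at most $\frac14|\cA|^2+C\eta^2z|K|^2+C\delta^2\bar z^2$. Since $\eta^2\ll\gamma$ and $\delta^2\le\gamma^3$, integration in time and \eqref{zeta} give
\begin{equation}\label{en}
I+[\cA]\le C\varepsilon^2\nu(M)+C\gamma[q].
\end{equation}

Similarly, differentiate $\int|XK|^2d\nu$, integrate by parts and use \eqref{heat}. This bounds $[X_AX_AK]$ by $C([XK]+[K_+]+[\cA]+\varepsilon^2\nu(M))$. Two more integrations by parts give the same bound for $[XXK]$. Now apply Lemma \ref{garding} at each time, with $w=v\nu/\mu$. For any smooth $\cC^2_0$-valued $\bar K$ with $|\bar K|\le\delta$, and for $\eta$ small in terms of $R$, we get
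\begin{equation}\label{co}
[q]\le C\bigl([\cA]+[X\bar K]+R^{-2}[K-\bar K]+\varepsilon^2\nu(M)\bigr).
\end{equation}

\smallskip
\emph{Step 3: the choice of $\bar K$.}
We take for $\bar K$ an average of the future values of $K_0$, which are smooth at larger scales. For a small $\beta>0$ let
\[
\dot{\bar K}=\beta\gamma v(\bar K-K_0),\qquad\bar K(T)=0 .
\]
Then $|\bar K|\le\delta$. Since $|\dot K_0|\le Cvq$, \eqref{hardy} with $\lambda=\beta\gamma$ gives
\[
[\bar K-K_0]\le(\beta\gamma)^{-1}I+C(\beta\gamma)^{-2}[q].
\]
By \eqref{evol}, the function $F=X\bar K$ satisfies the hypothesis of \eqref{hardy} with $\lambda=\gamma/2$ and $f=\beta\gamma(|XK|+\eta|\bar K-K_0|)$. So
\[
[X\bar K]\le8\beta^2\bigl([q]+\eta^2[\bar K-K_0]\bigr).
\]
If $\eta\le1/R$, then \eqref{co} becomes
\[
[q]\le C\bigl([\cA]+\beta^2[q]+(R\beta\gamma)^{-2}([q]+I)+\varepsilon^2\nu(M)\bigr).
\]
Choose $\beta$ small, and take $R$ to be a large multiple of $(\beta\gamma)^{-1}$. Then $[q]\le C([\cA]+I+\varepsilon^2\nu(M))$, with $C$ independent of $\gamma$. Substitute this in \eqref{en} and choose $\gamma$ small. We obtain $I\le C\varepsilon^2\nu(M)$. The constants have been chosen in the order $N_0,\Lambda,\beta,\gamma,R,\ell,\delta$.

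\smallskip
\emph{Step 4: conclusion.}
Let $k_0=|K(x_0,T)|$. Since $|YK|\le1$, we have $|K(T)|\ge k_0/2$ on the $\hat g$-ball of radius $k_0/2$ about $x_0$. By the Bishop--Gromov inequality this ball has $\nu$-measure at least $k_0^n\nu(M)/C$. Hence $k_0^{n+2}\le C\varepsilon^2$. The point $x_0$ was arbitrary, and $T$ may be replaced by any earlier time. Lemma \ref{schauder} applied to \eqref{heat}, together with interpolation, now gives
\[
\|K\|_s\le C(\varepsilon+\sup|K|)\le C\varepsilon^{2/(n+2)} .
\]
For small $\varepsilon$ this is less than $\delta/2$. Proposition \ref{apriori} is proved.\qed

\subsection{The case when the flow does not slow down}\label{nil}

Take a solution of \eqref{flow}, \eqref{initial} on a maximal time interval, and suppose that $\max_Mm>\frac12$ at all times. By \eqref{evol},
\[
\partial_tg\le-\gamma vg,\qquad\partial_t\hat g\le-\gamma v\hat g .
\]
So the diameter of $\hat g$ does not increase. As $|Y\psi|\le N_0$, both $m$ and $v$ are bounded below by a positive constant. On a finite time interval, \eqref{boot}, \eqref{evol} and Gronwall's lemma bound $\omega$ in $C^3$ and $|\det\theta|$ from below, in fixed coordinates. Hence the solution exists for all time.

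The diameter of $g$ then tends to zero, while its sectional curvature stays bounded. By Gromov's theorem \cite{Gromov78}, a closed $n$-manifold with sufficiently small $\max|\mathrm{sec}|\cdot\operatorname{diam}^2$ has a finite cover $M'$ diffeomorphic to a nilmanifold.

It remains to show that $b_1(M')\le r$. Lift the flow to $M'$, take a large time, and use averaged $L^2$ norms. Let $a$ be a harmonic $1$-form of norm one, and let $\bar a\in\n^*$ be the mean of its components. Bochner's formula gives $\|Xa\|\le C$. The Poincar\'e inequality under a curvature bound gives $\|a-\bar a\|\le C\operatorname{diam}M'$, so $|\bar a|$ is close to $1$. Averaging the identity
\[
X_Aa_B-X_Ba_A=a([X_A,X_B])
\]
over $M'$ gives $|c_{AB}^C\bar a_C|\le C\eta$. Since $c$ is onto, $\bar a|_W$ is small. Thus $a\mapsto\bar a|_V$ is injective, and we are in case (1) of Theorem \ref{main}.

\subsection{The case when the flow slows down: a stable version of Fried's theorem}\label{hopf}

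In the remaining case $m\le\frac12$ everywhere at some time. Apply the next proposition to $\hat\omega$ at that time, with $\delta$ small. This completes the proof of Theorem \ref{main}.

\begin{proposition}
Given $N_0$ and $\Lambda$, there is $\delta'>0$ with the following property. If a closed connected manifold carries a Cartan form with
\begin{equation}\label{stall}
\|K\|_s\le\delta',\qquad\|\Lambda\vartheta\|_s\le N_0,\qquad\Lambda X_A\vartheta_A+\Lambda^2|\vartheta|^2\ge\tfrac12,
\end{equation}
then it is finitely covered by $S^{n-1}\times S^1$.
\end{proposition}

\begin{proof}
Suppose that $(M_j,\omega_j)$ are counterexamples with $\delta'\to0$. All limits in $j$ are taken along a fixed nonprincipal ultrafilter. Constants may now depend on $N_0$ and $\Lambda$.

Let $X^0_A$ be the left-invariant frame of $N$, and write $t\cdot y$ for the dilations. A \emph{similarity} is a composition of a dilation and a left translation. A function is \emph{harmonic} if it is killed by $\sum_{|A|=1}(X_A^0)^2$. The fundamental solution of this operator has the form $\Phi(y)=\|y\|^{2-Q}$, where $\|y\|$ is symmetric, homogeneous of degree one, and smooth and positive away from $0$ \cite{Folland}. In this proof balls and spheres refer to $\|\cdot\|$. Harmonic functions satisfy the strong maximum principle, the Harnack inequality and the unique continuation property \cite{Bony}. In particular, the restriction of $\Phi(y_*^{-1}y)$ to any open set determines the pole $y_*$.

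\smallskip
\emph{Step 1: charts.}
A \emph{chart} on a domain $U\subset N$ is a sequence of maps $F_j$ to $M_j$, defined on an exhaustion of $U$, such that $F_j^*\omega_j\to\omega_0^h$ in $C^{s-2}_{\rm loc}$ for some function $h$. We put $\rho=e^h$. The composition of a chart with a similarity is a chart.

Given initial values, a path $y(t)$ in $N$ is \emph{developed} into $M_j\times\R$ by solving
\begin{equation}\label{develop}
\theta_j(\dot x)=e^{h\ad E}\omega_0(\dot y),\qquad\dot h=-\vartheta_j(\dot x).
\end{equation}
Since $|\vartheta_j|\le C$, we have $|\frac d{dt}\rho^2|\le C(1+\rho)|\omega_0(\dot y)|$. So the development exists until $\rho$ reaches zero. For a family of paths, the defect in \eqref{develop} in the direction of the parameter solves a linear ODE whose source is the curvature. It therefore tends to zero as long as $\rho$ is bounded below. Consequently:
\begin{itemize}
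\item developing the rays $t\mapsto t\cdot y$ in a ball gives a chart, if $\rho$ is locally bounded below;
\item two charts for which $(F_j,h)$ agree asymptotically at one point agree asymptotically along every path from that point in their common domain;
\item charts can be continued along paths while $\rho$ is bounded below, and the continuation is asymptotically invariant under homotopies through such paths.
\end{itemize}
Maps which agree asymptotically can be interpolated in exponential coordinates. So on a simply connected domain these continuations glue to a chart.

\smallskip
\emph{Step 2: the radius.}
For a sequence $\mathbf x=(x_j)$ with $x_j\in M_j$, let $R(\mathbf x)$ be the radius of the largest open ball about $0$ carrying a chart with $F_j(0)=x_j$ and $\rho(0)=1$. This is the analogue of the function used by Fried \cite{Fried}. Clearly $R\ge1/C$.

We claim that $R\le C$. Suppose that such a chart exists on the ball of radius $R'\ge1$. Let $0\le f\le1$ be the dilate by $R'$ of a fixed bump function on the unit ball, with $f(0)=1$. At a maximum of $f/\rho$ we have $\rho\le f$, and $h-\log f$ has a minimum. The frame of $\omega_0^h$ is $X_A=\rho^{|A|}X^0_A$. So at this point $|Xh|\le C/R'$ and $X_AX_Ah\ge-C/R'^2$. Since $\vartheta=-dh$, the last inequality in \eqref{stall} gives $\frac12\le C/R'^2$, as claimed.

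In a chart, put $b(y)=\rho(y)R\bigl((F_j(y))\bigr)$. This is the radius of the largest ball about $y$ to which the germ of the chart at $y$ extends. It is lower semicontinuous, and
\begin{equation}\label{brho}
\rho/C\le b\le C\rho .
\end{equation}
For each $y_0$ there is $y_*$ such that
\begin{equation}\label{touch}
b(y)\le\|y_*^{-1}y\|\ \text{ for $y$ near $y_0$, with equality at }y_0 .
\end{equation}
Indeed, let $y_0=0$. On the maximal ball $\rho^2$ is Lipschitz. By maximality it tends to zero at some boundary point $y_*$. For $y$ near $0$, the function $t\mapsto\|y^{-1}(t\cdot y_*)\|$ on $[0,1]$ is largest at $t=1$. If \eqref{touch} failed, the maximal ball about $y$ would therefore contain the closed ray from $0$ to $y_*$, along which $\rho\to0$. This is impossible.

Thus $b$ is continuous, and $b^{2-Q}$ is touched from below at each point by a harmonic function. The strong maximum principle gives:
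\begin{itemize}
\item[($*$)] if $f$ is harmonic on a connected open set, $\kappa>0$, and $f-\kappa b^{2-Q}$ attains its minimum, then this difference is constant, and \eqref{touch} is an equality near each point.
\end{itemize}

We also need that $R$ is a limit of functions on the $M_j$. For $\lambda>0$ let $R_j^\lambda(x)$ be the largest radius up to which the developments of all rays from $(x,0)$ have $\rho>\lambda$. Then $\lim R_j^\lambda(x_j)\le R(\mathbf x)$. By \eqref{brho}, applied in the maximal ball, the difference tends to zero with $\lambda$, uniformly in $\mathbf x$. Letting $\lambda=\lambda_j$ tend to zero slowly, we get functions $R_j$ with $R(\mathbf x)=\lim R_j(x_j)$ for all $\mathbf x$.

\smallskip
\emph{Step 3: a conserved flux.}
We use an analogue of the Gauduchon gauge \cite{Gauduchon}. The operator $\sum_{|A|=1}(X_A+\vartheta_A)X_A$ on $M_j$ generates a diffusion, which has an invariant measure $\Gamma_j\mu$. By H\"ormander's theorem and the strong maximum principle, $\Gamma_j$ is smooth and positive. Normalize it by $\min\Gamma_j=1$. Invariance means that the $(n-1)$-form
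\[
\Theta_j=\sum_{|A|=1}\bigl(X_A\Gamma_j+\Gamma_j\dv_\mu X_A-\Gamma_j\vartheta_A\bigr)\,\iota_{X_A}\mu
\]
is closed. The hypoelliptic estimate of the local $C^3$ norm of $\Gamma_j$ by its local supremum involves only finitely many derivatives of the coefficients. We take $s\ge10$ so large that $C^{s-2}$ bounds on the form suffice. This choice depends only on $n$.

The functions $\sum_A|X_A\log\Gamma_j|^{1/|A|}$ are uniformly bounded. Otherwise rescale $\omega_j$ by constants so that their maxima equal $1$, and pull back by the exponential map at a maximum point. After normalization, the $\Gamma_j$ converge to a nonconstant positive harmonic function on $N$. This contradicts the Harnack inequality, which is invariant under dilations.

Consequently, in a chart where $\Gamma_j\circ F_j$ is bounded at one point, the function
\[
\Gamma=\rho^{2-Q}\lim\Gamma_j\circ F_j
\]
is defined, and the convergence is in $C^2_{\rm loc}$. For $\omega_0^h$ we have $\mu=\rho^{-Q}dy$, and $\dv_\mu X_A=(1-Q)X_Ah$ when $|A|=1$. Hence
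\begin{equation}\label{flux}
F_j^*\Theta_j\longrightarrow\sum_{|A|=1}(X^0_A\Gamma)\,\iota_{X^0_A}dy .
\end{equation}
In particular $\Gamma$ is harmonic.

\smallskip
\emph{Step 4: the first neck.}
Put $\kappa_j=\Gamma_jR_j^{Q-2}$ and $\kappa=\lim_j\inf_{M_j}\kappa_j$. Then $0<\kappa<\infty$. Call $\mathbf x$ \emph{minimal} if $\lim\kappa_j(x_j)=\kappa$; such sequences exist. In every chart where $\Gamma$ is defined,
\[
G:=\Gamma-\kappa b^{2-Q}\ge0,
\]
and $G$ vanishes exactly at the minimal points.

Take a chart at a minimal point. By ($*$), $G$ vanishes identically in it and in all its continuations. So \emph{every sequence at bounded distance from a minimal one is minimal.} Moreover $b(y)=\|y_*^{-1}y\|$, where the pole $y_*$ does not change under continuation. By \eqref{brho}, $\rho$ stays bounded below along every path in $N\setminus\{y_*\}$, and this domain is simply connected. After a similarity we get a chart on $N\setminus\{0\}$ with $\Gamma=\kappa\Phi$, in which the given point lies on the unit sphere.

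For $\varsigma>0$, call a map $F\colon\{\frac18<\|y\|<8\}\to M_j$ a \emph{$\varsigma$-neck} if there is a function $h$, with $|h|\le C$, such that $F^*\omega_j$ and $e^{(2-Q)h}\Gamma_j\circ F$ are $\varsigma$-close in $C^1$ to $\omega_0^h$ and $\kappa\Phi$. By the previous paragraph and a diagonal argument, for each $\varsigma$ there is $\iota>0$ such that, for almost all $j$,
\begin{equation}\label{neck}
\text{every $x\in M_j$ with $\kappa_j(x)\le\kappa+\iota$ lies on the unit sphere of a $\varsigma$-neck.}
\end{equation}

Say that a neck $F'$ \emph{follows} $F$ if $F'(y')$ is $\varsigma$-close to $F(y)$ for some $\|y'\|=1$ and $\|y\|=\frac12$. Then $F'$ is $C^1$-close to $y\mapsto F(\frac12\cdot y)$ on $\{\frac12\le\|y\|\le2\}$, with an error tending to zero with $\varsigma$. Indeed, by continuous dependence in \eqref{develop} the two necks differ approximately by a similarity. This similarity nearly preserves the density $\Phi$ on an open set, so it nearly fixes the pole. We fix a small $\varsigma$ and the corresponding $\iota$.

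\smallskip
\emph{Step 5: continuation of the neck.}
Start with the neck $F^0$ given by the chart of Step 4. Given $F^i$, take a point $x^{i+1}$ on its sphere of radius $\frac12$. If $\kappa_j(x^{i+1})>\kappa+\iota$, stop. Otherwise \eqref{neck} provides a neck $F^{i+1}$ which follows $F^i$.

Suppose that the process never stops. Since $M_j$ is compact, two of the points $x^i$ are $\varsigma$-close, and we obtain a periodic chain of necks. Place the $i$-th neck of this chain at $\|y\|\approx2^{-i}$ and interpolate on the overlaps. This gives a local diffeomorphism $N\setminus\{0\}\to M_j$ which is invariant under a nontrivial dilation. It descends to a covering $S^{n-1}\times S^1\to M_j$, contrary to our assumption.

So the process stops, at a sequence of points $\mathbf x$ which is not minimal. By Step 4 the number of steps tends to infinity with $j$. Read the chain backwards from its last neck and let $j\to\infty$. Each neck is close to a chart on $\{\frac14<\|y\|<4\}$, because only paths and homotopies of bounded length are needed to construct this chart. Consecutive charts differ by similarities close to the dilation by $2$. They therefore glue to a chart on a neighborhood of $\{\|y\|\ge1\}$. Its unit sphere is at bounded distance from $\mathbf x$, and $\Gamma\to0$ at infinity.

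The unit spheres of all the necks of a chain are homotopic in $M_j$, and $\Theta_j$ is closed. By \eqref{flux}, the flux of $\Gamma$ through the unit sphere is thus the same as in the first neck, i.e.\ it equals the flux of $\kappa\Phi$. Cut $\Gamma$ off near the unit sphere. By the maximum principle the resulting function is the convolution of $\Phi$ with a compactly supported function, whose integral is determined by the flux. Hence
\[
\Gamma=(\kappa+o(1))\Phi\quad\text{at infinity}.
\]

Next, $b(y)\le(1+o(1))\|y\|$. Otherwise there are $t>0$ and points $y\to\infty$ with $b(y)\ge(1+t)\|y\|$. Follow the ray from $y$ towards $0$ until it first meets the unit sphere. At that point the maximal ball about $y$ shows that $b$ is arbitrarily large, which contradicts the continuity of $b$.

It follows that $0\le G\le o(\Phi)$ at infinity. Since $\mathbf x$ is not minimal, $G\ge t$ on the unit sphere for some $t>0$. The function $G-t\Phi$ is nonnegative on this sphere, negative far away, and tends to zero at infinity. So it attains a negative minimum in $\{\|y\|>1\}$. By ($*$) it is constant, which is absurd.
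\end{proof}

\appendix

\section{Proof of Proposition \ref{generic}}\label{app}

Condition (2) of Definition \ref{stiff} is Zariski open. So is the condition that all grading-preserving derivations are multiples of $\ad E$. If the latter holds for one bracket, then the generic stabilizer in $\mathrm{SL}(V^{\mathbb C})\times\mathrm{SL}(W^{\mathbb C})$ is finite. By Popov's criterion \cite{Popov}, a representation of a semisimple group with reductive generic stabilizer has closed generic orbits. It therefore suffices to find one bracket satisfying these two open conditions.

\subsection*{The construction}
Let $\mathcal G$ be a graph on $\{1,\dots,r\}$ with all degrees at most $k/3$. Let $N[i]$ consist of $i$ and its neighbors, and let $\mathcal G_m$ be the graph obtained by deleting $N[m]$. Assume that
\begin{enumerate}
\item[(a)] if $l\notin\{i,j\}$, then $l$ has a neighbor outside $N[i]\cup N[j]$;
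\item[(b)] each $\mathcal G_m$ is connected and not bipartite;
\item[(c)] any two of the graphs $\mathcal G_m$ have at least $k+2$ common edges.
\end{enumerate}

For $(r,k)=(20,9)$ take the dodecahedron. It is cubic of girth $5$, which gives (a). Each $\mathcal G_m$ is connected and contains a pentagon. Only $9$ of the $30$ edges meet $N[m]$, which gives (c).

For $r\ge41$ and $18\le k\le3r-74$ take the Cayley graph of $\mathbb Z/r$ with generators $\pm1,\pm4,\pm10$. Listing the differences of the generators shows that at most two of the six neighbors of a vertex $l\ne i$ lie in $N[i]$, so (a) holds. The arc $\{11,\dots,r-11\}$ of $\mathcal G_0$ is connected, contains a $5$-cycle, and is adjacent to every other vertex of $\mathcal G_0$, so (b) holds. At most $36$ of the $3r$ edges meet $N[m]$, so (c) holds.

For large $r$ and $2r\le k\le r^2/100$ take a random graph with edge probability $\frac12$. By Chernoff's inequality, with probability tending to one its degrees are at most $2r/3$, it satisfies (a) and (b), and any two $\mathcal G_m$ share at least $(1-o(1))r^2/64$ edges.

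Put $c(e_i,e_j)=\lambda_{ij}=-\lambda_{ji}\in W$ for the edges $ij$, and $c(e_i,e_j)=0$ otherwise. Let $W_m=c(V,e_m)$. We choose the vectors $\lambda_{ij}$ generically. Then any $k$ of them are independent, and:
\begin{itemize}
\item[(d)] if $A\in\operatorname{End}W$ satisfies $A\lambda_{ij}\equiv s_{ij}\lambda_{ij}\pmod{W_m}$ on all edges of $\mathcal G_m$, then all these $s_{ij}$ are equal.
\end{itemize}
To see (d), take any $k+2$ of these edges. Use the vectors of $k$ of them as a basis, let $\mathbf s\in\R^k$ be the corresponding scalars, and call the other two vectors $y,y'$. Then $\mathbf s-s_y\mathbf 1\in W_m/y$ and $\mathbf s-s_{y'}\mathbf 1\in W_m/y'$, where division is coordinatewise. So it suffices that the sum $\R\mathbf 1+W_m/y+W_m/y'$ be direct. This is a Zariski open condition. It holds for $y=\mathbf 1$, $y'=1/x$ and $W_m=\operatorname{span}(x,x^3,\dots,x^{2d-1})$, where $d$ is the degree of $m$ and $x\in\R^k$ has distinct nonzero entries.

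\subsection*{Derivations}
Let $c(Bx,y)+c(x,By)=Ac(x,y)$. Given $l\ne i$, take a neighbor $m$ of $l$ outside $N[i]$. The equation for $(e_i,e_m)$ shows that the $e_l$-component of $Be_i$ vanishes. So $B=\operatorname{diag}(b_i)$ and $A\lambda_{ij}=(b_i+b_j)\lambda_{ij}$. By (d) and (b), $b_i$ is constant on each $\mathcal G_m$. By (a) and (c), $B$ is a scalar, and the derivation is a multiple of $\ad E$.

\subsection*{Cohomology}
Let $c^a\in\wedge^2V^*$ be the components of $c$. If $\sum_ac^a\wedge f_a=0$ with $f_a\in V^*$, then all $f_a$ vanish. This is seen by evaluating on $(e_i,e_j,e_m)$ for the edges $ij$ of $\mathcal G_m$. Together with the independence of the $c^a$, it shows that every scalar $2$-cocycle of $\n$ lies in $\wedge^2V^*$.

Let $K=K^W+K^V+K^E$ be a cocycle of degree $j>0$. The first nonzero component among $K^E,K^V,K^W$ consists of scalar cocycles. So it is $K^E$ with $j=2$, or $K^V$ with $j=1$. It remains to remove this component by a coboundary in these two cases.

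\smallskip
\emph{Degree two.} Here $\beta=K^E\in\wedge^2V^*$, and each $\xi^m\wedge\beta$ lies in the ideal generated by the $c^a$. Evaluate on $(e_i,e_j,e_m)$ with $i,j\in\mathcal G_m$. We get $\beta(e_i,e_j)=f_m(c(e_i,e_j))$ for some $f_m\in W^*$. By (c), $f_m=f$ does not depend on $m$, and by (a) every pair $i,j$ lies in some $\mathcal G_m$. So $\beta=f\circ c$, which is the $E$-component of a coboundary.

\smallskip
\emph{Degree one.} Here $T=K^V\in\wedge^2V^*\otimes V$, and the cocycle equation has the form
\begin{equation}\label{cocycle}
\sum_{\rm cyc}c(T(x,y),z)=\sum_{\rm cyc}A_zc(x,y),\qquad A\in V^*\otimes\operatorname{End}W .
\end{equation}
The $V$-components of the coboundaries are the maps $f(x)y-f(y)x+\Psi c(x,y)$ with $f\in V^*$ and $\Psi\colon W\to V$. Write $T_{ij}=T(e_i,e_j)=\sum_lT_{ij}^le_l$ and $A_m=A_{e_m}$. There is no implicit summation below.

Let $i,j$ be nonadjacent and $l\notin\{i,j\}$, and let $m$ be the neighbor of $l$ given by (a). For $(e_i,e_j,e_m)$ the right-hand side of \eqref{cocycle} vanishes. The edges at $i,j,m$ are distinct and at most $k$ in number, so $T^l_{ij}=0$. Thus $T_{ij}=t_{ij}e_j-t_{ji}e_i$ for nonadjacent $i,j$.

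For an edge $ij$ of $\mathcal G_m$, equation \eqref{cocycle} now reads
\begin{equation}\label{edge}
A_m\lambda_{ij}=(t_{mi}+t_{mj})\lambda_{ij}+c(T_{ij},e_m).
\end{equation}
By (d) and (b), $t_{mi}$ depends only on $m$. After subtracting the coboundary with $f(e_m)=t_{mi}$, we may assume that $T$ vanishes on nonadjacent pairs.

Then \eqref{edge} shows that $A_m$ takes values in $W_m$. For a neighbor $l$ of $m$, let $\Psi^l_m\in W^*$ be the $\lambda_{lm}$-coordinate of $A_m$. We have $T_{ij}^l=\Psi_m^l(\lambda_{ij})$ on the edges of $\mathcal G_m$. By (c), $\Psi^l_m=\Psi^l$ does not depend on $m$. Subtract the coboundary with $\Psi=\sum_l\Psi^le_l$. By (a), we then have $T_{ij}\in\operatorname{span}(e_i,e_j)$ for every edge, and \eqref{edge} gives $A=0$.

Finally, for an edge $ij$ take a neighbor $m$ of $j$ outside $N[i]$. Equation \eqref{cocycle} gives $T_{ij}^j\lambda_{jm}+T^j_{jm}\lambda_{ji}=0$, so $T^j_{ij}=0$. Hence $T=0$, and Proposition \ref{generic} is proved.\qed

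\end{document}
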